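\documentclass[reqno]{amsart}
\usepackage{amssymb, amsthm, amsmath, enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\prof}[1]{\widehat{#1}}
\newcommand{\dsg}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\aug}{\mathfrak{a}}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\gr}{gr}

\title{Subgroups of profinitely rigid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20E18, 20E26, 16S15}
\keywords{Profinite rigidity, embedding theorems, residually-$p$ groups.}

\begin{document}

\begin{abstract}
  We prove that every countable virtually residually-$p$ group, and in particular every finitely generated linear group, embeds in a finitely generated profinitely rigid group. The single prime $p$ cannot be replaced by a pair of primes.
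\end{abstract}

\maketitle

\section{Introduction}

Write $\prof{\Gamma}$ for the profinite completion of a group $\Gamma$, and $\prof{\Gamma}_p$ for its pro-$p$ completion. A finitely generated residually finite group $\Gamma$ is \textbf{profinitely rigid} if it is, up to isomorphism, the only finitely generated residually finite group with profinite completion $\prof{\Gamma}$. By a theorem of Dixon, Formanek, Poland and Ribes \cite{DFPR}, this amounts to saying that the list of finite quotients of $\Gamma$ singles it out among all such groups.\medskip

Rigid groups have so far been found one family at a time. The known examples include certain Kleinian groups and triangle groups \cite{BMRS20,BMRS21}, affine Coxeter groups \cite{CHMV}, and several families of metabelian groups \cite{Bl,Wy1,Wy2}. Proofs for free groups and surface groups have been announced by Goel (see \cite[Section~1]{KV}). All of these groups are linear. On the other side, a direct product of two free groups need not be rigid \cite{PT}, and uncountably many groups may share one profinite completion \cite{Py,NS}. If only nilpotent quotients are taken into account, rigidity fails even for free groups \cite{Ba}. Recent surveys of the subject are \cite{Br,KK}.\medskip

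This leaves open a basic structural problem: which groups occur as subgroups of profinitely rigid groups? A subgroup must be countable and residually finite. We prove that a mild strengthening of these two conditions is sufficient. Recall that a group is \textbf{residually-$p$} if its homomorphisms to finite $p$-groups separate its elements.

\begin{thm}\label{thm:main}
  Let $H$ be a countable group which is virtually residually-$p$ for some prime $p$. Then $H$ embeds in a profinitely rigid group. So does any finite direct product of such groups, where the prime may depend on the factor.
\end{thm}

The hypothesis is known to hold for finitely generated linear groups \cite[Chapter~4]{We}, for $\operatorname{Aut}(F_n)$ \cite{Lu}, for $\operatorname{Out}(F_n)$ and mapping class groups \cite{Pa}, and for fundamental groups of compact $3$-manifolds \cite{AF}. It also holds for the $2^{\aleph_0}$ finitely generated residually finite $2$-groups of Grigorchuk \cite{Gr}, and a countable group can contain only countably many of these. Hence:

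\begin{cor}
  Each of the following embeds in a profinitely rigid group: a finitely generated linear group over any field, $\operatorname{Aut}(F_n)$, $\operatorname{Out}(F_n)$, the mapping class group of a closed orientable surface, the fundamental group of a compact $3$-manifold, and a Grigorchuk group. There are $2^{\aleph_0}$ profinitely rigid groups which contain an infinite finitely generated torsion group.
\end{cor}

When $H$ itself is residually-$p$, far fewer quotients are needed to recognize the ambient group.

\begin{thm}\label{thm:pro-p}
  Every countable residually-$p$ group embeds in a $12$-generated residually-$p$ group $Q$ with the following properties.
  \begin{enumerate}
    \item Every finitely generated group $\Delta$ with $\prof{\Delta}_p\cong\prof{Q}_p$ maps onto $Q$.
    \item Let $\mathcal{C}$ be the class of finite groups, finite solvable groups, finite nilpotent groups or finite $p$-groups. A finitely generated residually-$\mathcal{C}$ group with the same quotients in $\mathcal{C}$ as $Q$ is isomorphic to $Q$.
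  \end{enumerate}
\end{thm}

Some hypothesis beyond residual finiteness is needed. For any two primes $p\ne q$, Proposition~\ref{prop:two} gives a finitely generated group which is residually a finite $\{p,q\}$-group and lies in no profinitely rigid group. Also, since there are only countably many finitely presented groups, the rigid groups above cannot in general be finitely presented.\medskip

Here is an outline of the argument. We construct $Q$ as a dense subgroup of a pro-$p$ group $P$, which lies in a quotient of an algebra of noncommutative power series. The leading words of the relations are chosen so that the associated graded algebra $A$ does not depend on their higher terms. We spend this freedom on making $Q$ contain $H$, have no proper dense subgroup, and contain a solution of every finite system of equations that can be solved in $P$. Now let $\Delta$ have the same completion as $Q$. Any finitely many relations of $\Delta$ can be solved in $P$, hence in $Q$. A computation of derivations into $A$ shows that, for a suitable finite set of relations, the solution in $Q$ is conjugate to the one in $P$, and therefore satisfies \emph{all} the relations of $\Delta$. We obtain an epimorphism $\Delta\to Q$. As in \cite{Bl}, it is then an isomorphism by the Hopfian argument of \cite[Theorem~3]{DFPR}.

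Several ingredients are adapted from earlier work. Relations with non-overlapping leading words were studied by Anick \cite{An}, and strongly free relations in pro-$p$ groups by Labute \cite{La}. The use of deep relations to push prescribed elements into a dense subgroup is due to Ershov and Jaikin-Zapirain \cite{Er,EJ}. Our treatment of equations is modelled on the construction of algebraically closed groups \cite{Sc}, and the passage from derivations to conjugacy is a filtered version of Weil's local rigidity argument~\cite{Wei}.

\section{\texorpdfstring{The groups $Q$}{The groups Q}}\label{sec:groups}

Fix a prime $p$ and a countable residually-$p$ group $H$. Then $H$ is a subgroup of a product $K$ of countably many finite $p$-groups. Choose a sequence $\kappa_1,\kappa_2,\dots$ which tends to $1$ in $K$ and generates $K$ topologically.

Consider the graph obtained from an $8$-cycle $v_0,\dots,v_7$ by adding four vertices $a,b,c,d$, which are joined respectively to $\{v_0,v_4\}$, $\{v_1,v_5\}$, $\{v_2,v_6\}$ and $\{v_3,v_7\}$. Let $V$ be its vertex set, and put $V_0=V\setminus\{a,b\}$. The graph is bipartite, with parts
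\[
  X=\{v_0,v_2,v_4,v_6,b,d\},\qquad Y=\{v_1,v_3,v_5,v_7,a,c\}.
\]
We also use a set of letters $Z=\{z_1,z_2,\dots\}$, regarded as isolated vertices. The \textbf{star} $\st(s)$ of a letter $s\in V\cup Z$ consists of $s$ and its neighbors.

\begin{lem}\label{lem:graph}
  \begin{enumerate}
    \item Every $v\in V$ has two neighbors $v',v''\in V_0$ such that $\st(v')\cap\st(v'')=\{v\}$.
    \item For every $s\in V\cup Z$, the set $V_0\setminus\st(s)$ spans a connected subgraph with at least one edge.
  \end{enumerate}
\end{lem}

\begin{proof}
  Every vertex has two neighbors on the $8$-cycle, and there are no cycles of length $3$ or $4$. This gives (1). In (2), the case $s\in Z$ is clear. Removing $\st(v_i)$ leaves an arc of five vertices of the cycle, and both $c$ and $d$ have a neighbor on this arc. Removing the star of $a$, $b$, $c$ or $d$ leaves two arcs. At least one of $c,d$ remains, and each one that remains is joined to both arcs.
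\end{proof}

Give the letters of $V$ degree $1$, and give $z_j$ degree $2j+1$, so that there are finitely many words of each degree. Let $T=\FF_p\dsg{V\cup Z}$ be the compact algebra of noncommutative power series in these letters, and let $T_n$ be the ideal of series involving only words of degree at least $n$. Order the letters so that $a$ comes first, followed by the rest of $Y$, then $X$, then $Z$. Order words by degree, and words of equal degree lexicographically. This order is preserved by left and right multiplication. The \textbf{leading word} of a nonzero series is the \emph{smallest} word occurring in it, and its \textbf{initial form} is its nonzero homogeneous component of smallest degree.

Let $F\le 1+T_1$ be the group generated by the elements $1+v$ for $v\in V$, and let $\overline{F}$ be its closure, which is a pro-$p$ group. We write $[f,f']=ff'-f'f$, and longer brackets are left-normed. Define
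\begin{align*}
  \ell_n&=[a,\underbrace{c,\dots,c}_{n-2},b]\qquad(n\ge 3),\\
  \ell_*&=\big[[a,d,v_6,v_1,v_4,v_7,v_2,v_5,v_0,v_3],[c,b]\big].
\end{align*}
Let $g_n,g_*\in F$ be given by the same expressions, with $1+v$ in place of each letter $v$ and group commutators in place of brackets. The identity
\begin{equation}\label{eq:comm}
  g^{-1}h^{-1}gh-1=g^{-1}h^{-1}[g-1,h-1]
\end{equation}
shows that $g_n-1$ and $g_*-1$ have initial forms $\ell_n$ and $\ell_*$. The leading word of $\ell_n$ is $ac^{n-2}b$. Each word occurring in $\ell_*$ contains every letter of $V$ exactly once. With $\tau=v_6v_1v_4v_7v_2v_5v_0v_3$, the words
\[
  w_*=ad\,\tau\,cb\qquad\text{and}\qquad w_*'=da\,\tau\,bc
\]
both occur in $\ell_*$ with coefficient $1$, and $w_*$ is the leading word. In each of $ac^{n-2}b$, $w_*$ and $w_*'$, no two consecutive letters are adjacent in the graph.

The assignment $z_j\mapsto\kappa_j-1$ defines a continuous epimorphism from $\FF_p\dsg{Z}$ to the completed group algebra $\FF_p[[K]]$. Denote its kernel by $I$.

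Our construction depends on a set $S$ of even integers $n\ge 4$, and on elements $r_n\in\overline{F}$ for $n\in S$ such that $r_n\equiv g_n\pmod{T_{n+1}}$. They are arbitrary until Proposition~\ref{prop:choice}. By a \textbf{relation} we mean one of the following series:
\begin{enumerate}[label=(R\arabic*)]
  \item $yx-xy$, where $y\in Y$ and $x\in X$ are adjacent;
  \item $g_*-1$;
  \item $g_{2j+1}-1-z_j$, where $j\ge 1$;
  \item $r_n-1$, where $n\in S$;
  \item a nonzero element of $I$ whose leading word has coefficient $1$.
\end{enumerate}
Let $J$ be the closed ideal of $T$ generated by the relations. Put $\Lambda=T/J$, let $\Lambda_n$ be the image of $T_n$, and let
\[
  A=\bigoplus_{n\ge 0}A_n,\qquad A_n=\Lambda_n/\Lambda_{n+1}.
\]
The group $U=1+\Lambda_1$ is a pro-$p$ group, and the normal subgroups $U_n=1+\Lambda_n$ form a base of neighborhoods of its identity. We define $Q\le P\le U$ to be the images of $F$ and $\overline{F}$. Thus $Q$ is a $12$-generated residually-$p$ group which is dense in $P$. All the relations lie in $T_2$, so $U/U_2=\FF_p^V$ independently of the choices, and $Q$ maps onto this group.

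Call a word \textbf{reduced} if none of its subwords is the leading word of a relation. The next statement is a power series form of the diamond lemma \cite{Be}.

\begin{lem}\label{lem:diamond}
  The leading word of a nonzero element of $J$ is not reduced.
\end{lem}

\begin{proof}
  The relations (R1)--(R4) have pairwise distinct leading words, namely the short words $yx$ and the long words $w_*$ and $ac^{n-2}b$. A long word starts with $a\in Y$, ends with $b\in X$, contains these two letters nowhere else, and contains no short word. It follows that two different occurrences of these leading words in any word are disjoint. They are also disjoint from occurrences of the leading words of (R5), which are nonempty words in $Z$.

  Call $u\rho u'$ a basic product if $u,u'$ are words and $\rho$ is a relation. For a word $w$, let $J_w$ and $J_{>w}$ be the closed linear spans of the basic products with leading word $\ge w$ and $>w$, respectively. We claim that two basic products with the same leading word $w$ are congruent modulo $J_{>w}$. Let them come from relations $\rho,\rho'$ with leading words $\omega,\omega'$. If the corresponding occurrences are disjoint, say $w=w_1\omega w_2\omega'w_3$, the difference of the two products is
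  \[
    w_1(\rho-\omega)w_2\rho'w_3-w_1\rho w_2(\rho'-\omega')w_3\in J_{>w}.
  \]
  If the occurrences meet, then either the products are equal or $\rho,\rho'\in I$. In the latter case the difference has the form $w_1fw_2$ with $f\in I$. It is therefore zero or a scalar multiple of a basic product, whose leading word must exceed $w$. This proves the claim.

  Consequently $J_w=J_{>w}$ if $w$ is reduced, and otherwise $J_w=\FF_pf_w+J_{>w}$ for a series $f_w$ with leading word $w$. A nonzero $f\in J$ lies in $J_w$ for the empty word $w$, and for only finitely many other words. For the largest such $w$ we have $f\notin J_{>w}$. Hence $w$ is not reduced, and it is the leading word of $f$.
\end{proof}

\begin{cor}\label{cor:basis}
  The algebra $A$ is the quotient of the free algebra $\FF_p\langle V\cup Z\rangle$ by the ideal generated by the initial forms of the relations. The reduced words form a basis of $A$.
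\end{cor}

\begin{proof}
  This quotient maps onto $A$. It is spanned by the reduced words, since any other word can be rewritten in terms of larger words of the same degree. If a nontrivial combination $f$ of reduced words of degree $n$ vanished in $A$, then $J$ would meet $f+T_{n+1}$, contrary to Lemma~\ref{lem:diamond}.
\end{proof}

\begin{cor}\label{cor:K}
  There is a continuous embedding $K\to P$ sending $\kappa_j$ to the image of $g_{2j+1}$.
\end{cor}

\begin{proof}
  By Lemma~\ref{lem:diamond}, a nonzero $f\in J\cap\FF_p\dsg{Z}$ has the same leading word as some element of $I$. Cancelling leading words repeatedly, and using that $I$ is closed, we get $f\in I$. Thus $\FF_p[[K]]\cong\FF_p\dsg{Z}/I$ embeds in $\Lambda$. By (R3) the embedding sends $\kappa_j$ to the image of $g_{2j+1}$, so it sends $K$ into $P$.
\end{proof}

We now make use of the relations (R4).

\begin{prop}\label{prop:choice}
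  The set $S$ and the elements $r_n$ can be chosen so that:
  \begin{enumerate}
    \item the embedding $K\to P$ sends $H$ into $Q$;
    \item no proper subgroup of $Q$ maps onto $U/U_2$;
    \item for every finitely presented group $G$ and homomorphism $\varphi\colon G\to P$, there is a homomorphism $\psi\colon G\to Q$ which agrees with $\varphi$ modulo $U_2$.
  \end{enumerate}
\end{prop}

\begin{proof}
  Let $t\in\overline{F}$, and let $L\le F$ be dense in $\overline{F}$. For any even $n\ge 4$ that has not been used yet, density provides $l\in L$ with $t^{-1}l\equiv g_n\pmod{T_{n+1}}$. We may add $n$ to $S$ and set $r_n=t^{-1}l$. Whatever choices are made later, the image of $t$ in $P$ will then lie in the image of $L$. We call this \textbf{pushing $t$ into $L$}, and note that $n$ may be taken as large as we wish.

  Start with $S=\varnothing$. We arrange the following countably many tasks in a sequence and carry them out in turn. Each of them adds finitely many elements to $S$.

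  For (1), there is a task for each $h\in H$. Apply Corollary~\ref{cor:K} with $S=\varnothing$, and choose $t\in\overline{F}$ representing $h$. The same element represents $h$ for every larger set of relations. Push $t$ into $F$.

  For (2), there is a task for each finitely generated $L\le F$ mapping onto $\FF_p^V$. Since $\overline{F}$ is generated by $|V|$ elements, the kernel of $\overline{F}\to\FF_p^V$ is its Frattini subgroup, and so $L$ is dense in $\overline{F}$. Push each generator $1+v$ into $L$. The image of $L$ will then be all of $Q$. Every subgroup of $Q$ mapping onto $\FF_p^V$ contains the image of such an $L$.

  For (3), there is a task for each finite presentation of a group $G$ and each homomorphism $\varepsilon\colon G\to\FF_p^V$. Let $\Lambda'$ and $P'$ be defined by the relations chosen so far. Suppose first that $\varepsilon$ lifts to a homomorphism $G\to P'$. Represent the images of the generators by elements of $\overline{F}$, and push these into $F$. The composition $G\to P'\to P$ will then be a lift of $\varepsilon$ with image in $Q$. Suppose next that there is no such lift. By compactness, there is $n_0\ge 2$ such that $\varepsilon$ does not lift to the image of $P'$ in the finite algebra $\Lambda'/\Lambda'_{n_0}$. From now on use only integers $n\ge n_0$. Then $\Lambda/\Lambda_{n_0}=\Lambda'/\Lambda'_{n_0}$, so $\varepsilon$ will not lift to $P$. In both cases, if $\varepsilon$ lifts to $P$ then it lifts to $Q$.
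\end{proof}

For the rest of the construction, $Q$ denotes a group satisfying Proposition~\ref{prop:choice}.

\section{Proof of the main theorems}

Proposition~\ref{prop:choice}(3) applies to finitely presented groups, while the groups that we have to compare with $Q$ are only finitely generated. The first three steps below bridge this gap.

\subsection{\texorpdfstring{The structure of $A$}{The structure of A}}

Let $M$ be the monoid generated by $V\cup Z$, subject to the relations that adjacent letters commute. Like every partially commutative monoid, it is cancellative. We call its elements \textbf{monomials}. The replacements $yx\to xy$ corresponding to (R1) terminate, and their left sides do not overlap. Hence every monomial has a unique representative to which no replacement applies, its \textbf{normal form}. In particular, distinct reduced words represent distinct monomials. By Corollary~\ref{cor:basis}, the natural epimorphism $\FF_p[M]\to A$ restricts to a linear isomorphism on the span of the reduced words. Let
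\[
  \sigma\colon A\to\FF_p[M]
\]
be the resulting linear section.

\begin{lem}\label{lem:section}
  The map $\sigma$ commutes with left and right multiplication by every $v\in V_0$.
\end{lem}

\begin{proof}
  We must show that the normal forms of $vw$ and $wv$ are reduced whenever $w$ is a reduced word. The normal form of $vw$ is obtained by inserting $v$ into $w$ after an initial segment consisting of letters of $X$. This segment is empty if $v\in X$, and is the longest initial segment made of neighbors of $v$ if $v\in Y$. The leading words of (R2)--(R5) start with $a$ or with a letter of $Z$. As $a\notin X$ and $v\ne a$, an occurrence of one of them would lie entirely to the right of the inserted letter, and so would be a subword of $w$.

  Similarly, the normal form of $wv$ is obtained by inserting $v$ before a final segment consisting of letters of $Y$. The leading words of (R2)--(R5) end with $b$ or with a letter of $Z$, and the same argument applies.
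\end{proof}

Commutators with the letters of $V_0$ can therefore be computed in $\FF_p[M]$, where they are easy to understand.

\begin{lem}\label{lem:koszul}
  Let $v,v'\in V$ be adjacent.
  \begin{enumerate}
    \item The centralizer of $v$ in $\FF_p[M]$ is spanned by the monomials in the letters of $\st(v)$.
    \item Let $B\subseteq\FF_p[M]$ be the span of the monomials which involve both a letter outside $\st(v)$ and a letter outside $\st(v')$. If $f,f'\in B$ satisfy $[v,f']=[v',f]$, then $f=[v,h]$ and $f'=[v',h]$ for some $h\in B$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Suppose that a monomial $w$ involves a letter outside $\st(v)$. In a word representing $w$, count the occurrences of $v$ before the first such letter, and those after the last such letter. These two numbers depend only on $w$, and the occurrences counted can be moved to the respective ends of the word. Multiplying by $v$ on one side raises the corresponding number by $1$ and preserves the other. Multiplying by $v'$ preserves both.

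  Thus every monomial of $B$ is uniquely of the form $v^i(v')^jw_0v^k(v')^l$, where $w_0$ is a monomial of $B$ for which the two numbers attached to $v$ and the two attached to $v'$ vanish. In other words, $B$ is a free module over the polynomial ring in the four operators of left and right multiplication by $v$ and $v'$. The operators $[v,\cdot\,]$ and $[v',\cdot\,]$ are coprime elements of this ring, which gives (2).

  In the same way, the monomials involving a letter outside $\st(v)$ span a free module over the polynomial ring in the two multiplications by $v$, so $[v,\cdot\,]$ is injective on their span. The remaining monomials commute with $v$, and (1) follows.
\end{proof}

Together with Lemmas~\ref{lem:graph}(1) and~\ref{lem:section}, this yields:

\begin{cor}\label{cor:centralizer}
  Let $v\in V$. An element of $\FF_p[M]$ or of $A$ which commutes with all the neighbors of $v$ in $V_0$ is a polynomial in $v$. In particular, for $m\ge 1$, no nonzero element of $A_m$ commutes with all of $V$.
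\end{cor}

\subsection{\texorpdfstring{Determining the derivations into $A$}{Determining the derivations into A}}

We regard $A$ as a bimodule over the free algebra $\FF_p\langle V\rangle$. The properties in Lemma~\ref{lem:graph} are variants of those which force a right-angled Artin group to have a finite outer automorphism group \cite{Lau}. They play a similar role in the first half of the next proof.

\begin{prop}\label{prop:derivation}
  Let $m\ge 2$, and let $\partial\colon\FF_p\langle V\rangle\to A$ be a derivation with $\partial v\in A_m$ for all $v\in V$. Suppose that $\partial[v,v']=0$ for all adjacent $v,v'$, and that $\partial\ell_*=0$. Then there is $h\in A_{m-1}$ such that $\partial v=[v,h]$ for all $v\in V$.
\end{prop}

\begin{proof}
  The inner derivations $[\,\cdot\,,h]$ with $h\in A_{m-1}$ satisfy the hypotheses, so we may subtract them from $\partial$.

  \emph{Step 1: the letters of $V_0$.} For $v\in V_0$ put $f_v=\sigma(\partial v)$. By Lemma~\ref{lem:section},
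  \begin{equation}\label{eq:edge}
    [v,f_{v'}]=[v',f_v]\qquad\text{for all adjacent }v,v'\in V_0.
  \end{equation}
  We claim that every family $(f_v)_{v\in V_0}$ of elements of degree $m$ in $\FF_p[M]$ satisfying \eqref{eq:edge} has the form
  \[
    f_v=[v,h]+\lambda_vv^m,
  \]
  where $h\in\FF_p[M]$ has degree $m-1$ and $\lambda_v\in\FF_p$. The algebra $\FF_p[M]$ is multigraded by the number of occurrences of each letter. Splitting the family into components, we may assume that each $f_v$ is homogeneous of multidegree $\mu+\mathbf{e}_v$, where $\mathbf{e}_v$ is the multidegree of $v$ and $\mu$ is a fixed integer vector. If $\mu$ has a negative entry, then at most one $f_v$ is nonzero.

  Otherwise, since $m\ge 2$, there is a letter $s$ with $\mu_s>0$. Every monomial of every $f_v$ then involves $s$. Let $D=V_0\setminus\st(s)$. For each edge $\{v,v'\}$ in $D$, Lemma~\ref{lem:koszul}(2) gives an element $h$, which we may take of multidegree $\mu$, with $f_v=[v,h]$ and $f_{v'}=[v',h]$. By Lemma~\ref{lem:koszul}(1), two edges of $D$ with a common vertex give the same $h$. By Lemma~\ref{lem:graph}(2), a single $h$ therefore works on all of $D$. Subtracting the family $([v,h])_{v\in V_0}$, we may assume that $f_v=0$ for $v\in D$. If $v\in V_0$ is adjacent to $s$, then it has a neighbor $v'\ne s$ in $V_0$, and $v'\in D$ because the graph is bipartite. By \eqref{eq:edge}, $f_v$ commutes with $v'$. As $s\notin\st(v')$, this forces $f_v=0$. So again at most one $f_v$ is nonzero, the one with $v=s$.

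  In both cases, the remaining $f_v$ commutes with the neighbors of $v$ in $V_0$, by \eqref{eq:edge}. It is thus a multiple of $v^m$ by Corollary~\ref{cor:centralizer}, and the claim is proved. Mapping back to $A$ and subtracting an inner derivation, we may assume that $\partial v=\lambda_vv^m$ for all $v\in V_0$.

  \emph{Step 2: the letters $a$ and $b$.} Let $s\in\{a,b\}$. For each neighbor $v$ of $s$ we have $v\in V_0$ and $[v,\partial s]=[s,\lambda_vv^m]=0$. By Corollary~\ref{cor:centralizer}, $\partial s=\lambda_ss^m$ for some $\lambda_s\in\FF_p$.

  \emph{Step 3: the scalars vanish.} Since $\ell_*$ is multilinear, we now have
  \begin{equation}\label{eq:lambda}
    0=\partial\ell_*=\sum_{v\in V}\lambda_v\,\ell_*|_{v\mapsto v^m}\qquad\text{in }A.
  \end{equation}
  Fix $v\in V$. Take the word $w_*$ if $v\in V_0$, and the word $w_*'$ if $v\in\{a,b\}$, so that $v$ is neither its first nor its last letter. Let $w_v$ be the result of replacing $v$ by $v^m$ in this word.

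  No subword of $w_v$ occurs in the initial form of a relation. Indeed, $w_v$ has no letters from $Z$, and no two of its consecutive letters are adjacent. A subword containing both $a$ and $b$ contains some $v_i$, so it does not occur in any $\ell_n$. A subword containing every letter of $V$ is the whole of $w_v$, which is too long to occur in $\ell_*$. By Corollary~\ref{cor:basis}, taking the coefficient of $w_v$ therefore induces a linear functional on $A$. Applying it to \eqref{eq:lambda} gives $\lambda_v=0$.
\end{proof}

\subsection{Reduction to finitely many relations}

We next transfer Proposition~\ref{prop:derivation} from derivations to homomorphisms. The direct factor $C$ below will be needed only for Theorem~\ref{thm:main}.

\begin{prop}\label{prop:local}
  Let $E$ be a finitely generated group and let $N\trianglelefteq E$. Suppose that the pro-$p$ completion of $E/N$ is identified with $\prof{Q}_p\times C$ for some pro-$p$ group $C$, and let $\varphi$ be the composition
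  \[
    E\to\prof{Q}_p\times C\to\prof{Q}_p\to P.
  \]
  Then there is a finite set $N_0\subseteq N$ with the following property. Every homomorphism $\psi\colon E\to U$ which kills $N_0$ and agrees with $\varphi$ modulo $U_2$ is conjugate to $\varphi$ by an element of $U$, and in particular kills $N$.
\end{prop}

\begin{proof}
  We write $\aug$ for the augmentation ideal of any group algebra over $\FF_p$. The algebra $\FF_p[E]/\aug^{13}$ is finite, so some finite set $N_0\subseteq N$ has the same image in it as $N$. Let $G$ be the quotient of $E$ by the normal closure of $N_0$, and view $\varphi$ and $\psi$ as homomorphisms of $G$. We have $\FF_p[G]/\aug^{13}=\FF_p[E/N]/\aug^{13}$. Hence the natural map from $G$ to the finite $p$-group $1+\aug/\aug^{13}$ factors through a continuous homomorphism
  \[
    \theta\colon\prof{Q}_p\times C\to 1+\aug/\aug^{13}.
  \]

  Let $\gr\FF_p[G]=\bigoplus_j\aug^j/\aug^{j+1}$. For $v\in V$ and $\gamma\in C$, let $\xi_v$ and $\eta_\gamma$ be the classes of $\theta(1+v)-1$ and $\theta(\gamma)-1$ in $\aug/\aug^2$. These classes span $\aug/\aug^2$. In $\prof{Q}_p\times C$, the generators attached to adjacent vertices commute, the element $g_*$ is trivial, and $C$ commutes with $Q$. Since $\ell_*$ has degree $12$, applying $\theta$ and \eqref{eq:comm} gives
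  \begin{equation}\label{eq:graded}
    [\xi_v,\xi_{v'}]=0\ \ (v,v'\text{ adjacent}),\qquad\ell_*\big((\xi_v)_{v\in V}\big)=0,\qquad[\xi_v,\eta_\gamma]=0
  \end{equation}
  in $\gr\FF_p[G]$. The homomorphism $\overline{\varphi}\colon\gr\FF_p[G]\to A$ induced by $\varphi$ sends $\xi_v$ to $v$ and $\eta_\gamma$ to $0$.

  Suppose that $\psi$ agrees with $\varphi$ modulo $U_m$ for some $m\ge 2$. Extend both maps linearly to $\FF_p[G]$, and put $\delta=\psi-\varphi$. Then $\delta(\aug)\subseteq\Lambda_m$ and
  \[
    \delta(ff')=\delta(f)\psi(f')+\varphi(f)\delta(f'),
  \]
  so $\delta(\aug^j)\subseteq\Lambda_{j+m-1}$ for all $j$. Since $m\ge 2$, the maps $\psi$ and $\varphi$ induce the same homomorphism of graded algebras. Therefore $\delta$ induces a linear map $\overline{\delta}\colon\gr\FF_p[G]\to A$ of degree $m-1$ with
  \[
    \overline{\delta}(ff')=\overline{\delta}(f)\overline{\varphi}(f')+\overline{\varphi}(f)\overline{\delta}(f').
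  \]
  By the first two equations in \eqref{eq:graded}, Proposition~\ref{prop:derivation} applies to the derivation given by $v\mapsto\overline{\delta}(\xi_v)$. So there is $h\in A_{m-1}$ with $\overline{\delta}(\xi_v)=[v,h]$ for all $v$. By the third equation, $\overline{\delta}(\eta_\gamma)$ commutes with all of $V$, and so it vanishes by Corollary~\ref{cor:centralizer}. Thus $\overline{\delta}(\xi)=[\overline{\varphi}(\xi),h]$ for every $\xi\in\aug/\aug^2$.

  Lift $h$ to $\tilde{h}\in\Lambda_{m-1}$, and put $u_m=1+\tilde{h}\in U_{m-1}$. For every $g\in G$ we get
  \[
    \psi(g)\equiv\varphi(g)+[\varphi(g),\tilde{h}]\equiv u_m^{-1}\varphi(g)u_m\pmod{\Lambda_{m+1}}.
  \]
  Hence $u_m\psi u_m^{-1}$ is a homomorphism of $G$ which agrees with $\varphi$ modulo $U_{m+1}$. Starting from $m=2$ and repeating, we obtain elements $u_m\in U_{m-1}$ whose products $u_m\cdots u_3u_2$ converge in $U$. The limit conjugates $\psi$ to $\varphi$.
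\end{proof}

\subsection{\texorpdfstring{Conclusion of the proofs of Theorems~\ref{thm:main} and~\ref{thm:pro-p}}{Conclusion of the proofs}}

We use two standard properties of profinite groups (see \cite{DFPR} and \cite[Sections 2.5 and 3.2]{RZ}).

\begin{fact}\label{fact:hopf}
  \begin{enumerate}
    \item Topologically finitely generated profinite groups with the same finite continuous quotients are topologically isomorphic.
    \item A continuous surjective endomorphism of a topologically finitely generated profinite group is injective.
  \end{enumerate}
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:pro-p}]
  The group $Q$ contains $H$ by Proposition~\ref{prop:choice}(1). Suppose that $\prof{\Delta}_p\cong\prof{Q}_p$, and write $\Delta=E/N$ with $E$ free of finite rank. Let $\varphi$ and $N_0$ be as in Proposition~\ref{prop:local}, with $C=1$. Apply Proposition~\ref{prop:choice}(3) to the quotient of $E$ by the normal closure of $N_0$. We get $\psi\colon E\to Q$ which kills $N_0$ and agrees with $\varphi$ modulo $U_2$. By Proposition~\ref{prop:local}, $\psi$ factors through $\Delta$. Since $\varphi(E)$ is dense in $P$, the group $\psi(E)$ maps onto $U/U_2$, and so $\psi(E)=Q$ by Proposition~\ref{prop:choice}(2). This proves (1).

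  Now let $\Delta$ be as in (2). By Fact~\ref{fact:hopf}(1), the pro-$\mathcal{C}$ completions of $\Delta$ and $Q$ are isomorphic, and hence so are their pro-$p$ completions. The epimorphism $\Delta\to Q$ from (1) induces an epimorphism of pro-$\mathcal{C}$ completions, which is injective by Fact~\ref{fact:hopf}(2). As $\Delta$ embeds in its pro-$\mathcal{C}$ completion, $\Delta\to Q$ is an isomorphism.
\end{proof}

Finite extensions and several primes are handled by a wreath product.

\begin{prop}\label{prop:wreath}
  Let $Q_1,\dots,Q_r$ be groups satisfying Proposition~\ref{prop:choice} for primes $p_1,\dots,p_r$, and let $\Sigma$ be a finite group. Then $\Gamma=(Q_1\times\dots\times Q_r)\wr\Sigma$ is profinitely rigid.
\end{prop}

\begin{proof}
  The group $\Gamma$ is finitely generated and residually finite. Let $\Delta=E/N$ be residually finite, with $E$ free on $e_1,\dots,e_k$, and suppose that $\prof{\Delta}\cong\prof{\Gamma}$. Write $P_i$ for the pro-$p_i$ group constructed together with $Q_i$, and consider the composition
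  \[
    \varphi\colon E\to\prof{\Gamma}=\Big(\prod_i\prof{Q_i}\Big)\wr\Sigma\to\Big(\prod_iP_i\Big)\wr\Sigma.
  \]
  The kernel $E_0$ of the induced epimorphism $E\to\Sigma$ is finitely generated and contains $N$. The profinite completion of $E_0/N$ is $\prod_{i,\alpha}\prof{Q_i}$, where $\alpha$ runs over $\Sigma$. Passing to the maximal pro-$p_i$ quotient, we see that Proposition~\ref{prop:local} applies to each coordinate $\varphi_{i,\alpha}\colon E_0\to P_i$ of $\varphi|_{E_0}$. Let $N_0\subseteq N$ be the union of the finite sets that it provides.

  Write $\varphi(e_j)=((x_{j,\alpha})_{\alpha\in\Sigma},\beta_j)$. With the elements $\beta_j\in\Sigma$ fixed, the condition that $N_0$ be killed is a finite system of group equations, without constants, in the unknowns $x_{j,\alpha}$. A solution in $P_i$ is the same thing as a homomorphism to $P_i$ from a certain finitely presented group. Applying Proposition~\ref{prop:choice}(3) for each $i$, we obtain a homomorphism $\psi\colon E\to\Gamma$ which kills $N_0$ and induces the same map to $(\prod_i\FF_{p_i}^V)\wr\Sigma$ as $\varphi$. By Proposition~\ref{prop:local}, every coordinate of $\psi|_{E_0}$ kills $N$. Thus $\psi$ factors through $\Delta$.

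  It remains to see that $\psi$ is onto. List the direct factors of $\Pi=\prod_{i,\alpha}Q_i$ as $R_1,\dots,R_n$, and let $\Phi_j\trianglelefteq R_j$ be the kernel of the map from $R_j$ to the corresponding group $\FF_{p_i}^V$. Put $L=\psi(E_0)$. Since $\varphi(E_0)$ is dense in $\prod_{i,\alpha}P_i$, we have $L\Phi_1\cdots\Phi_n=\Pi$. The subgroup $L'=L\Phi_2\cdots\Phi_n$ then satisfies $(L'\cap R_1)\Phi_1=R_1$. By Proposition~\ref{prop:choice}(2) it contains $R_1$, so $L'=\Pi$. Removing the groups $\Phi_j$ one at a time in this way gives $L=\Pi$.

  We have found an epimorphism $\Delta\to\Gamma$. It is injective by Fact~\ref{fact:hopf}(2), because $\Delta$ is residually finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Let $H$ be a finite direct product of groups as in the theorem. It has a normal subgroup of finite index $H_0=H_1\times\dots\times H_r$, where $H_i$ is countable and residually-$p_i$. Embed each $H_i$ in a group $Q_i$ as in Proposition~\ref{prop:choice}. By the Kaloujnine--Krasner theorem, $H$ embeds in $H_0\wr(H/H_0)$, and hence in $(Q_1\times\dots\times Q_r)\wr(H/H_0)$. This group is profinitely rigid by Proposition~\ref{prop:wreath}.
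\end{proof}

\section{An example with two primes}

We end by showing that the restriction to one prime in Theorem~\ref{thm:main} is needed. The example is in the spirit of the groups in \cite{Py,NS}. It rests on Gruenberg's observation \cite{Gru} that a finite quotient of a wreath product identifies distant lamps.

\begin{prop}\label{prop:two}
  Let $p\ne q$ be primes. There is a $3$-generated solvable group $H$, which is residually a finite $\{p,q\}$-group, such that every finitely generated residually finite group $\Gamma\ge H$ has the same profinite completion as uncountably many pairwise non-isomorphic finitely generated residually finite groups.
\end{prop}

\begin{proof}
  Let $\KK=\FF_p[\zeta]$, where $\zeta$ is a primitive $q$th root of unity. Let $W=(\Z/q\Z)\wr\Z$, with lamp generator $x$ and shift $t$, and put $x_j=t^jxt^{-j}$. For $n\ge 1$, let $W$ act on the space $M_n$ of functions $\Z/q^n\Z\to\KK$, with $t$ translating and $x$ multiplying the value at $0$ by $\zeta$. Let $\chi_n\in M_n$ be the indicator function of $0$, let $\chi=(\chi_n)_n$, and define
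  \[
    H=\langle x,t,\chi\rangle\le\Big(\prod_nM_n\Big)\rtimes W.
  \]
  This group is solvable, and its elements are separated by its maps to the finite $\{p,q\}$-groups $M_n\rtimes\big((\Z/q\Z)\wr(\Z/q^n\Z)\big)$.

  Put $B=\prod_n\KK\chi_n$ and $B_0=\bigoplus_n\KK\chi_n$. As $x$ acts on $B$ by the scalar $\zeta$, every $x$-invariant subgroup of $B$ is a $\KK$-subspace. For $f\in B$ and $j\ge 1$, let $f'=(\zeta-1)^{-1}f$, and let $f^{(j)}\in B_0$ be obtained from $f$ by keeping only the coordinates $n$ with $q^n\mid j$. Then
  \begin{equation}\label{eq:truncate}
    (x-1)f'=f,\qquad(x_j-1)f'=f^{(j)}.
  \end{equation}
  Taking $f=\chi$ and $j=q^n$ shows that $B_0\le H$.

  Let $\Gamma\ge H$ be finitely generated and residually finite. In any finite quotient of $\Gamma$ some $t^j$ with $j\ge 1$ is trivial, so that $x$ and $x_j$ have the same image. By \eqref{eq:truncate}, each $f\in B_0$ then has the same image as $f^{(j)}$. Hence the inclusion of $B_0$ extends to a continuous homomorphism $\iota\colon B\to\prof{\Gamma}$, which respects the actions of $x$ and of each $x_j$. Its image is an infinite compact group, and is therefore uncountable.

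  For $f\in B$, let $\Gamma_f=\langle\Gamma,\iota(f)\rangle\le\prof{\Gamma}$. This group is finitely generated and residually finite, and it contains $\iota(f')$. By \eqref{eq:truncate} again, in any finite quotient of $\Gamma_f$ the element $\iota(f)$ has the same image as some $f^{(j)}\in\Gamma$. So $\prof{\Gamma}\to\prof{\Gamma_f}$ is onto. Its composition with the map $\prof{\Gamma_f}\to\prof{\Gamma}$ induced by inclusion is the identity, and thus it is an isomorphism.

  The countable groups $\Gamma_f$ cover $\iota(B)$, so there are uncountably many of them. The subgroup $\Gamma_f\le\prof{\Gamma}$ can be recovered from the abstract homomorphism $\Gamma\to\Gamma_f$, by inverting the induced isomorphism of completions. There are only countably many homomorphisms from $\Gamma$ to a given countable group, so each isomorphism class contains only countably many of the subgroups $\Gamma_f$.
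\end{proof}

\begin{thebibliography}{99}

\bibitem{An} D.~J. Anick, \emph{Non-commutative graded algebras and their Hilbert series}, J. Algebra \textbf{78} (1982), 120--140.

\bibitem{AF} M.~Aschenbrenner and S.~Friedl, \emph{3-manifold groups are virtually residually $p$}, Mem. Amer. Math. Soc. \textbf{225} (2013), no.~1058.

\bibitem{Ba} G.~Baumslag, \emph{Groups with the same lower central sequence as a relatively free group. I. The groups}, Trans. Amer. Math. Soc. \textbf{129} (1967), 308--321.

\bibitem{Be} G.~M. Bergman, \emph{The diamond lemma for ring theory}, Adv. Math. \textbf{29} (1978), 178--218.

\bibitem{Bl} G.~Blachar, \emph{Profinite rigidity of lamplighter groups}, arXiv preprint, 2024.

\bibitem{Br} M.~R. Bridson, \emph{Chasing finite shadows of infinite groups through geometry}, arXiv:2504.11684.

\bibitem{BMRS20} M.~R. Bridson, D.~B. McReynolds, A.~W. Reid and R.~Spitler, \emph{Absolute profinite rigidity and hyperbolic geometry}, Ann. of Math. (2) \textbf{192} (2020), 679--719.

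\bibitem{BMRS21} M.~R. Bridson, D.~B. McReynolds, A.~W. Reid and R.~Spitler, \emph{On the profinite rigidity of triangle groups}, Bull. Lond. Math. Soc. \textbf{53} (2021), 1849--1862.

\bibitem{CHMV} S.~M. Corson, S.~Hughes, P.~M\"oller and O.~Varghese, \emph{Profinite rigidity of affine Coxeter groups}, Math. Z. \textbf{311} (2025).

\bibitem{DFPR} J.~D. Dixon, E.~W. Formanek, J.~C. Poland and L.~Ribes, \emph{Profinite completions and isomorphic finite quotients}, J. Pure Appl. Algebra \textbf{23} (1982), 227--231.

\bibitem{Er} M.~Ershov, \emph{Kazhdan quotients of Golod--Shafarevich groups}, with appendices by A.~Jaikin-Zapirain, Proc. Lond. Math. Soc. (3) \textbf{102} (2011), 599--636.

\bibitem{EJ} M.~Ershov and A.~Jaikin-Zapirain, \emph{Groups of positive weighted deficiency and their applications}, J. Reine Angew. Math. \textbf{677} (2013), 71--134.

\bibitem{Gr} R.~I. Grigorchuk, \emph{Degrees of growth of finitely generated groups and the theory of invariant means}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{48} (1984), 939--985.

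\bibitem{Gru} K.~W. Gruenberg, \emph{Residual properties of infinite soluble groups}, Proc. London Math. Soc. (3) \textbf{7} (1957), 29--62.

\bibitem{KK} H.~Kammeyer and S.~Kionke, \emph{Infinite groups from the profinite point of view}, arXiv:2506.08755.

\bibitem{KV} O.~Kharlampovich and A.~Vdovina, \emph{Grothendieck pairs, profinite rigidity and splitting epimorphisms}, arXiv:2612.37872.

\bibitem{La} J.~Labute, \emph{Mild pro-$p$-groups and Galois groups of $p$-extensions of $\mathbb{Q}$}, J. Reine Angew. Math. \textbf{596} (2006), 155--182.

\bibitem{Lau} M.~R. Laurence, \emph{A generating set for the automorphism group of a graph group}, J. London Math. Soc. (2) \textbf{52} (1995), 318--334.

\bibitem{Lu} A.~Lubotzky, \emph{Normal automorphisms of free groups}, J. Algebra \textbf{63} (1980), 494--498.

\bibitem{NS} N.~Nikolov and D.~Segal, \emph{Constructing uncountably many groups with the same profinite completion}, New Zealand J. Math. \textbf{52} (2021), 765--771.

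\bibitem{Pa} L.~Paris, \emph{Residual $p$ properties of mapping class groups and surface groups}, Trans. Amer. Math. Soc. \textbf{361} (2009), 2487--2507.

\bibitem{PT} V.~P. Platonov and O.~I. Tavgen', \emph{On Grothendieck's problem on profinite completions of groups}, Soviet Math. Dokl. \textbf{33} (1986), 822--825.

\bibitem{Py} L.~Pyber, \emph{Groups of intermediate subgroup growth and a problem of Grothendieck}, Duke Math. J. \textbf{121} (2004), 169--188.

\bibitem{RZ} L.~Ribes and P.~Zalesskii, \emph{Profinite groups}, second edition, Springer, 2010.

\bibitem{Sc} W.~R. Scott, \emph{Algebraically closed groups}, Proc. Amer. Math. Soc. \textbf{2} (1951), 118--121.

\bibitem{We} B.~A.~F. Wehrfritz, \emph{Infinite linear groups}, Springer, 1973.

\bibitem{Wei} A.~Weil, \emph{Remarks on the cohomology of groups}, Ann. of Math. (2) \textbf{80} (1964), 149--157.

\bibitem{Wy1} J.~Wykowski, \emph{Profinite rigidity over Noetherian domains}, arXiv preprint, 2025.

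\bibitem{Wy2} J.~Wykowski, \emph{The profinite rigidity of free metabelian groups}, arXiv preprint, 2025.

\end{thebibliography}

\end{document}
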